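\documentclass{amsproc}

\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\esf}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\zb}{\bar z}
\newcommand{\pb}{\bar p}
\newcommand{\on}{\overline{\nabla}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The isoperimetric problem in Berger spheres with short fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Berger sphere whose Hopf fibers are shorter than in the round
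metric. We prove that every closed, weakly stable surface of constant mean
curvature in $X$ is a rotational sphere or covers a Hopf torus. As a
consequence, we solve the isoperimetric problem in $X$ for all volumes. Up to
half of the total volume, the solutions are rotational balls if the fibers are
longer than an explicit threshold. Below the threshold they change exactly once,
from balls to solid tori.
\end{abstract}

\maketitle

\section{Introduction.}\label{sec:intro}

Let $X$ denote a Berger sphere, that is, the group ${\rm SU}(2)$ with a left
invariant metric whose isometry group has dimension four. The Hopf fibration is a
Riemannian submersion $\Pi\colon X\to\esf^2(\kappa)$ with constant bundle
curvature $\tau$, and $X$ is determined up to scaling by
\[
\alpha=4\tau^2/\kappa .
\]
One obtains $X$ from a round sphere by multiplying the length of the fibers by
$\sqrt\alpha$. In this paper we assume $0<\alpha<1$, and we find the
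\emph{isoperimetric domains} of $X$, i.e., the domains of least boundary area for
their volume.

The work of Meeks, Mira, P\'erez and Ros~\cite{mmpr1,mmpr2} classifies the
constant mean curvature spheres of all homogeneous three-manifolds. It leads to
the questions of whether these spheres are embedded, and whether they solve the
isoperimetric problem~\cite{mp}. Embeddedness was studied by Meeks, Mira and
P\'erez~\cite{mmp} through the left invariant Gauss map. They singled out the
Berger spheres with small $\alpha$ as spaces where it fails, by examples of
Torralbo~\cite{to}. In these spaces the spheres also fail to be isoperimetric for
some volumes. Their competitors are the \emph{Hopf tori} $\Pi^{-1}(\partial D)$,
which bound the \emph{solid Hopf tori} $\Pi^{-1}(D)$; here
$D\subset\esf^2(\kappa)$ is a round disk.

The boundary of an isoperimetric domain has the following property.

\begin{definition}
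Let $\Sigma$ be a closed, connected, oriented immersed surface of constant mean
curvature, with unit normal $N$ and shape operator $S$. Put $P=|S|^2+\Ric(N)$. We
say that $\Sigma$ is \emph{weakly stable} if
\[
Q(u):=\int_\Sigma|\nabla u|^2-Pu^2\geq0\qquad\text{whenever }\int_\Sigma u=0 .
\]
\end{definition}

\begin{theorem}\label{main}
Let $X$ be a Berger sphere with $0<\alpha<1$. Then every weakly stable surface in
$X$ is a rotational sphere or a finite covering of a Hopf torus. If
$\alpha\leq4/9$, the same holds in every lens space obtained as the quotient of
$X$ by a finite group of translations along the fibers.
\end{theorem}

Let $t_1>0$ be the solution of $\cosh t+t/\sinh t=\pi$, and let
$\alpha_1=1/\cosh^2t_1\approx0.166$. The complement of an isoperimetric domain is
isoperimetric, so the next statement covers all volumes.

\begin{theorem}\label{iso}
Let $X$ be a Berger sphere with $0<\alpha<1$ and total volume $\cV$. Up to
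congruence, its isoperimetric domains of volume $V\in(0,\cV/2]$ are the
following.
\begin{enumerate}[(1)]
\item If $\alpha>\alpha_1$, there is exactly one, a ball bounded by a rotational
sphere of constant mean curvature.
\item If $\alpha\leq\alpha_1$, there is $V_0\in(0,\cV/2]$ such that the only
solution is such a ball when $V<V_0$, and a solid Hopf torus when $V>V_0$. For
$V=V_0$ there is one solution of each kind. Moreover, $V_0=\cV/2$ only if
$\alpha=\alpha_1$.
\end{enumerate}
\end{theorem}

The closest earlier results are these.
\begin{enumerate}[(1)]
\item Torralbo and Urbano~\cite{tu} proved that for $1/3\leq\alpha<1$ a weakly
stable surface in $X$ is a sphere, except for the Clifford torus when
$\alpha=1/3$, and they solved the isoperimetric problem in that range. For every
$\alpha$ they also determined which spheres and Hopf tori are weakly stable, and
they compared the areas of the two families. To our knowledge, both problems have
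remained open for $\alpha<1/3$, a range that contains all the metrics with
isoperimetric tori.
\item Pedrosa and Ritor\'e~\cite{pr} solved the isoperimetric problem in
$\esf^2\times\esf^1$, where symmetrization reduces it to rotational surfaces.
Berger spheres have no reflections, and for small $\alpha$ they contain many other
embedded tori of constant mean curvature~\cite{lm,to}.
\item Espinar and Mira~\cite{em} recently proved that weakly stable surfaces in
the Heisenberg space are spheres. Their test functions rely on the Heisenberg
dilations.
\end{enumerate}

Our main tool is an extension of the right invariant Gauss map. Because
$\alpha<1$, the normal components of four Killing fields define a harmonic map
$\Phi\colon\Sigma\to\esf^3$; see Section~\ref{sec:gauss}. In
Section~\ref{sec:genus} we rule out genus greater than one, by playing the
classical Hersch--Yang--Yau estimate against an opposite estimate obtained from
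$\Pi$.

Section~\ref{sec:tori} treats tori and is the heart of the paper. Stability forces
$\Phi$ to lie in a great two-sphere or to have a polynomial Killing field of
length at most three. A symmetry of the associated flat connections shows that the
least length is even, and this reduces the problem to maps into a two-sphere.
Polynomial Killing fields come from the theory of harmonic tori~\cite{bfpp,hi,ps},
but we prove what we need about them. Theorems~\ref{main} and~\ref{iso} are
deduced in Section~\ref{sec:iso}.

\section{Berger spheres and the extended Gauss map.}\label{sec:gauss}

\subsection{Berger spheres.}
From now on $\kappa=1$, $0<\tau<1/2$ and $\varepsilon=1-\alpha=1-4\tau^2$. The
fibers of $X$ have length $4\pi\sqrt\alpha$, so $\cV=16\pi^2\sqrt\alpha$. Let $M$
be $X$ or its quotient by a finite group of translations along the fibers. We view
$\Pi\colon M\to\esf^2\subset\R^3$ as a vector valued function. Let $\xi$ be the
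unit vertical Killing field, and write $\theta(Y)=\la Y,\xi\ra$, $Y_h=d\Pi(Y)$. We
choose orientations so that $\on_Y\xi=\tau\,Y\times\xi$, and so that the isometry
$Y\mapsto Y_h+\theta(Y)\Pi$ from each tangent space to $\R^3$ preserves cross
products. Then
\begin{equation}\label{hess}
\on^2\Pi(Y,Z)=-\la Y_h,Z_h\ra\Pi+\tau\,\Pi\times\big(\theta(Y)Z_h+\theta(Z)Y_h\big).
\end{equation}
For horizontal $Y,Z$ this holds because $\Pi$ is a Riemannian submersion, and for
$Z=\xi$ it follows by differentiating $d\Pi(\xi)=0$.

\subsection{Surfaces of constant mean curvature.}
Let $\Sigma$ be a closed, connected, oriented surface immersed in $M$, with
$S=-\on N$ and constant $H=\frac12{\rm trace}\,S$. It is real analytic. Put
$\nu=\theta(N)$, $T=\xi-\nu N$ and $JY=N\times Y$. By~\cite{da},
\begin{equation}\label{daniel}
\begin{gathered}
\nabla_YT=\nu(SY-\tau JY),\qquad d\nu(Y)=-\la SY-\tau JY,T\ra,\\
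K=\det S+\tau^2+\varepsilon\nu^2 .
\end{gathered}
\end{equation}
Since $\Ric(N)=2\tau^2+\varepsilon(1-\nu^2)$, the potential of the Jacobi operator
$L=\Delta+P$ satisfies
\begin{equation}\label{pot}
P=1+4H^2+\varepsilon\nu^2-2K>0 .
\end{equation}
Taking the trace of \eqref{hess} on $T\Sigma$ gives
\begin{equation}\label{lap}
\Delta\Pi=2HN_h-(1+\nu^2)\Pi-2\tau\nu\,\Pi\times N_h .
\end{equation}

Let $z=x+iy$ be a conformal parameter with $J\partial_z=i\partial_z$ and induced
metric $\lambda|dz|^2$. Inner and cross products are always extended complex
bilinearly. Write
\[
A=\theta(\partial_z),\qquad S\partial_z=H\partial_z+\sigma\partial_{\zb},
\qquad m=H+i\tau .
\]
The first two equations in \eqref{daniel} become
\begin{equation}\label{danielz}
\nabla_zT=\nu(\bar m\,\partial_z+\sigma\,\partial_{\zb}),\qquad
\nu_z=-\bar mA-\sigma\bar A .
\end{equation}

\subsection{The extended Gauss map.}
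Define $\iota\colon TM\to\R^3\times\R=\R^4$ and $\bn\colon M\to\R^4$ by
\[
\iota(Y)=\big(\Pi\times Y_h+2\tau\theta(Y)\Pi,\ \sqrt\varepsilon\,\theta(Y)\big),
\qquad \bn=(\sqrt\varepsilon\,\Pi,\,-2\tau).
\]
Then $|\bn|=1$, and $\iota$ maps each tangent space isometrically onto
$\bn^\perp$. If $C=Y\times Z$, then $Y_h\times Z_h=\theta(C)\Pi$,
$\Pi\times C_h=\theta(Z)Y_h-\theta(Y)Z_h$ and $(\on_Y\theta)(Z)=-\tau\theta(C)$.
With \eqref{hess}, this gives
\begin{equation}\label{diota}
(\on_Y\iota)(Z)=\tau\,\iota(Y\times Z)+\sqrt\varepsilon\,\theta(Y\times Z)\,\bn .
\end{equation}
This is skew in $Y,Z$, so the four components of $\iota$ are dual to Killing
fields.

\begin{definition}
The \emph{extended Gauss map} of $\Sigma$ is
$\Phi=\iota(N)\colon\Sigma\to\esf^3\subset\R^4$. We write
$\Phi=(\mu,\sqrt\varepsilon\,\nu)$, and we call $\Phi$ \emph{full} if its image
lies in no great two-sphere.
\end{definition}

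\begin{lemma}\label{lem:Phi}
The map $\Phi$ satisfies $L\Phi=0$, and so it is harmonic. If
$w=\iota(\partial_z)$, then
\begin{gather}
\Phi_z=-mw-\sigma\bar w-i\sqrt\varepsilon A\,\bn,\label{Phiz}\\
\nu\mu_z-\mu\nu_z=-i\,(N_h+2H\Pi)_z .\label{exact}
\end{gather}
\end{lemma}

\begin{proof}
Normal components of Killing fields lie in the kernel of $L$. Equation
\eqref{Phiz} follows from \eqref{diota} and $\partial_z\times N=-i\partial_z$. The
horizontal part of this last identity is
$\nu\,\Pi\times\Pi_z-A\,\Pi\times N_h=i\Pi_z$. Equivalently, the $\R^3$-component
$w'$ of $w$ satisfies $\nu w'-A\mu=i\Pi_z$. Hence \eqref{danielz} and \eqref{Phiz}
give
\[
\nu\mu_z-\mu\nu_z=-i\big(m\Pi_z-\sigma\Pi_{\zb}+\nu A\Pi+2\tau A\,\Pi\times N_h\big).
\]
By \eqref{hess},
$(N_h)_z=-H\Pi_z-\sigma\Pi_{\zb}+\nu A\Pi+\tau A\,\Pi\times N_h+\tau\nu\,\Pi\times\Pi_z$,
and \eqref{exact} follows.
\end{proof}

By \eqref{Phiz}, the holomorphic Hopf differential of $\Phi$ is
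$(m\sigma\lambda-\varepsilon A^2)\,dz^2$. This is the Abresch--Rosenberg
differential~\cite{ar}.

\section{Surfaces of genus greater than one.}\label{sec:genus}

Let $W=\int_\Sigma(1+4H^2+\varepsilon\nu^2)$.

\begin{lemma}\label{lem:twoW}
If $\alpha\leq4/9$ and $\Sigma$ is weakly stable in $M$, then $\int_\Sigma P<2W$.
\end{lemma}

\begin{proof}
Brackets denote averages over $\Sigma$. Put $n=[\nu^2]$, $k=[P]$ and $B=k-1-n$.
Suppose that $k\geq2(1+4H^2+\varepsilon n)$. As $\varepsilon>1/2$, we have
$B\geq8H^2+1$. Choose a unit vector $a\in\R^3$ and $s\in\R$ with $[P\Pi]=ksa$, and
define
\begin{gather*}
t=\la\Pi,a\ra,\qquad u=\la N_h,a\ra,\qquad v=\la\Pi\times N_h,a\ra,\\
c=[t],\qquad b=[(t-c)^2]+[u^2],\qquad d=[|\nabla t|^2].
\end{gather*}
Since $|\nabla t|^2=1-t^2-u^2$, we have $b+d=1-c^2$.

We apply weak stability to the three components of $\Pi-[\Pi]$, for which
$|\nabla\Pi|^2=1+\nu^2$, and also to $t-c$. Using $|[\Pi]|\geq|c|$ and the
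Cauchy--Schwarz inequality, we get
\begin{equation}\label{tests}
k(1-2sc+c^2)\leq1+n,\qquad k(s-c)^2\leq[P(t-c)^2]\leq d .
\end{equation}
Hence, for every $\rho>0$,
\[
k(b+d)\leq1+n+2kc(s-c)\leq(1+n)(b+d+c^2)+\rho kd+c^2/\rho .
\]
Choose $\rho k=B/(1+2n)$, and put $Z=b+\frac{2n}{1+2n}d$ and $F=(1+n)(1+2n)$. The
last inequality becomes
\begin{equation}\label{upper}
BZ\leq(2+3n+F/B)\,c^2 .
\end{equation}

Next we bound $c$ in terms of $Z$. Averaging \eqref{lap} gives
\[
(1+n)c=2H[u]-[(\nu^2-n)(t-c)]-2\tau[\nu v].
\]
The vector $\xi\times N$ is tangent to $\Sigma$ and $v=dt(\xi\times N)$, so
$v^2\leq(1-\nu^2)|\nabla t|^2$. The numbers $y_1=[(\nu^2-n)^2]$ and
$y_2=[\nu^2(1-\nu^2)]$ are nonnegative and add up to $n(1-n)$. By Cauchy--Schwarz,
\[
(1+n)^2c^2\leq\Big(\sqrt{(4H^2+y_1)b}+\sqrt{\alpha y_2d}\Big)^2
\leq\Big(4H^2+y_1+\alpha\frac{1+2n}{2n}\,y_2\Big)Z,
\]
where the term with $y_2$ is omitted if $n=0$. Both $n(1-n)$ and
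$\frac\alpha2(1-n)(1+2n)$ are at most $1/4$, because $\alpha\leq4/9$. So the last
parenthesis is at most $4H^2+\frac14\leq\frac14(2B-1)$. Together with
\eqref{upper}, this yields
\[
\Big(4B(1+n)^2-(2B-1)(2+3n+F/B)\Big)c^2\leq0 .
\]
Since $B\geq1$ and $F>2n$, the coefficient of $c^2$ is
\[
B(2n+4n^2)-3n-4n^2+F/B>2n(B+1/B)-3n\geq0 .
\]
Thus $c=0$. Now \eqref{tests} gives $B\leq0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:genus}
If $\alpha\leq4/9$, a weakly stable surface in $M$ has genus at most one.
\end{proposition}

\begin{proof}
Let $g$ be the genus. There is a nonconstant holomorphic map $\Sigma\to\esf^2$ of
degree at most $\lfloor(g+3)/2\rfloor$, and after composing it with a M\"obius
transformation its components have mean zero; see~\cite{rr,yy}. Using them as test
functions, and using \eqref{pot}, we obtain
\[
W+8\pi(g-1)=\int_\Sigma P\leq8\pi\lfloor(g+3)/2\rfloor .
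\]
If $g\geq2$, this gives $W\leq8\pi\leq8\pi(g-1)$. Then $\int_\Sigma P\geq2W$,
contrary to Lemma~\ref{lem:twoW}.
\end{proof}

\section{Weakly stable tori.}\label{sec:tori}

The objective of this section is the next result, valid for all $\alpha\in(0,1)$.

\begin{proposition}\label{prop:tori}
A weakly stable torus in $M$ is a finite covering of a Hopf torus.
\end{proposition}

Throughout the section $\Sigma=\C/\Lambda$ is a weakly stable torus, and
$p=\Phi_z$. The constant $\la p,p\ra$ is not zero. Otherwise
$\sigma=\varepsilon A^2/(m\lambda)$, and \eqref{danielz} gives
$m\nu_z=-A(|m|^2+\varepsilon|A|^2/\lambda)$, so $T$ vanishes at a maximum of
$\nu$. At each zero of $T$ we would have $\nabla T=\pm(H-\tau J)$, so all zeros
would have index $+1$, which is impossible on a torus. After a linear change of
$z$, we assume
\[
\la p,p\ra=1 .
\]
Write $p=q+ir$, with $q=\Phi_x/2$ and $r=-\Phi_y/2$. Then $q\perp r$ and
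$|q|^2=1+|r|^2$.

Let $E=\Phi^*T\esf^3=\iota(T\Sigma)\oplus\R\bn$, and let $D$ be its Levi-Civita
connection. We orient $E$ by $(\iota(Y),\iota(JY),\bn)$, and in this section
$\times$ is the cross product of $E$. Put
\[
p'=D_zp,\quad \pb'=D_{\zb}\pb,\quad c=p\times\pb,\quad
e=\la p,\pb\ra=1+2|r|^2,\quad j=\la\pb,p\times p'\ra .
\]
Note that $\la p,p'\ra=0$. Harmonicity and the formula $D_zY=Y_z+\la Y,p\ra\Phi$
give, for every section $Y$ of $E\otimes\C$,
\begin{equation}\label{comm}
D_{\zb}p=0,\qquad D_{\zb}D_zY-D_zD_{\zb}Y=c\times Y,\qquad D_{\zb}(p\times p')=c .
\end{equation}
If $L$ acts on the four components of $Y$, the part of $LY$ tangent to $\esf^3$ is
\begin{equation}\label{jac}
\tfrac4\lambda\big(D_zD_{\zb}Y-\pb\times(p\times Y)\big).
\end{equation}
By \eqref{comm}, this vanishes for $Y=p$, $Y=\pb$ and $Y=p\times p'$. In
particular $Lr$ is parallel to $\Phi$, that is,
$Lr=-2\la\nabla\Phi,\nabla r\ra\Phi$. So, unless $r\equiv0$, the lowest order term
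of the Taylor series of $r$ at any of its zeros is a harmonic polynomial.

\subsection{Consequences of stability.}
The first lemma is a version of an argument of Ritor\'e and Ros~\cite{rr} for tori
in space forms.

\begin{lemma}\label{lem:notfull}
If $\Phi$ is not full, then $\Sigma$ covers a Hopf torus.
\end{lemma}

\begin{proof}
Let $a$ be a constant unit vector orthogonal to $\Phi$. Then $r=fU$, where
$U=a\times q/|q|$ and $f$ is a smooth function. Suppose $f\not\equiv0$. It has a
zero, since otherwise $\Phi$ would be a covering of a two-sphere by a torus. Its
lowest order term there is harmonic, so $f$ changes sign. Integrating
$\la r,Lr\ra=0$ over $\{\pm f>0\}$ gives
\[
Q(f^\pm)=-\int_{\{\pm f>0\}}f^2|\nabla U|^2 .
\]
This is negative, because $\la U_y,\Phi\ra=2f$. A combination of $f^+$ and $f^-$
with mean zero contradicts weak stability.

Hence $p$ is real. By \eqref{Phiz}, this means $\sigma=\bar m$ and $\bar A=-A$, so
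$\nu$ is constant by \eqref{danielz}. As $L\nu=0$ and $P>0$, we get $\nu=0$. Thus
$\Sigma$ covers the preimage under $\Pi$ of a curve of constant geodesic
curvature.
\end{proof}

The next lemma is a dimension count of the kind used in~\cite{ka} to compare the
Morse index of a harmonic map with the index of its Schr\"odinger operator.

\begin{lemma}\label{lem:relation}
If $\Phi$ is full, there is $(b_0,b_1,b_2)\in\C^3-\{0\}$ such that
\begin{equation}\label{relation}
b_0\,j_z+b_1\,e_z+b_2\,e_{\zb}=0 .
\end{equation}
\end{lemma}

\begin{proof}
For $Y\colon\Sigma\to\C^4$ let $\mathcal{Q}(Y)=-\int_\Sigma\la\bar Y,LY\ra$. This
Hermitian form is nonnegative on maps with mean zero. For $a\in\R^4$, the usual
conformal field $V_a=a-\la a,\Phi\ra\Phi$ satisfies
\[
\mathcal{Q}(V_a)=\int_\Sigma2|\nabla\la a,\Phi\ra|^2-P|V_a|^2
=\int_\Sigma P\big(3\la a,\Phi\ra^2-|a|^2\big).
\]
The quadratic form $a\mapsto\int_\Sigma P\la a,\Phi\ra^2$ is positive definite and
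has trace $\int_\Sigma P$. So two of its eigenvalues are less than
$\frac13\int_\Sigma P$, and $a\mapsto\mathcal{Q}(V_a)$ is negative definite on a
two-dimensional complex subspace $\mathcal{N}\subset\C^4$.

Consider the maps $V_a+Y$ with $a\in\mathcal{N}$ and
$Y=b_0\,p\times p'+b_1p+b_2\pb$. They depend linearly on five complex parameters,
so one of them, with parameters not all zero, has mean zero. By \eqref{jac}, $LY$
is parallel to $\Phi$. Hence $0\leq\mathcal{Q}(V_a+Y)=\mathcal{Q}(V_a)$, which
forces $a=0$. Now $Y$ minimizes $\mathcal{Q}$ among maps with mean zero, so $LY$
is a constant vector. Being everywhere parallel to $\Phi$, it is zero. Finally,
$0=\la LY,\Phi\ra=-2\la\nabla Y,\nabla\Phi\ra$ says that
$\la\pb,Y\ra_z+\la p,Y\ra_{\zb}=0$, which is \eqref{relation}.
\end{proof}

\subsection{Polynomial Killing fields.}
For $\zeta\in\C^*$, define a connection on $E\otimes\C$ by
\[
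\nabla^\zeta_zY=D_zY+\zeta^{-1}p\times Y,\qquad
\nabla^\zeta_{\zb}Y=D_{\zb}Y+\zeta\,\pb\times Y .
\]
It preserves inner and cross products, it is real when $|\zeta|=1$, and it is flat
by \eqref{comm}.

\begin{definition}
A \emph{polynomial Killing field} of \emph{length} $\ell$ is a Laurent polynomial
$\eta(\zeta)=\sum_{k=k_0}^{k_0+\ell}\eta_k\zeta^k$, whose coefficients are smooth
sections of $E\otimes\C$ over $\Sigma$ with $\eta_{k_0},\eta_{k_0+\ell}\not\equiv0$,
such that $\nabla^\zeta\eta(\zeta)=0$ for all $\zeta$.
\end{definition}

\begin{lemma}\label{lem:pkf}
If $\Phi$ is full, there is a polynomial Killing field of length at most three.
\end{lemma}

\begin{proof}
Take $b_0,b_1,b_2$ as in \eqref{relation}. As $\Phi$ is full, the open set
$\Sigma'=\{r\neq0\}$ is dense.

\emph{Step 1: a candidate on $\Sigma'$.} Let
\[
\eta_{-1}=b_0\,p\times p'+b_1p,\qquad
\Xi=p\times D_z\eta_{-1}-b_2\,\pb\times\pb' .
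\]
We have $\la p,D_z\eta_{-1}\ra=0$, and
$\la c,\Xi\ra=\la\pb,D_z\eta_{-1}\ra+b_2\la p,\pb'\ra=0$ by \eqref{relation}. So on
$\Sigma'$ we can write
\[
\Xi=hq+gr=\chi\pb-\varphi p,\qquad 2\chi=ig+h,\quad2\varphi=ig-h .
\]
Here $h=\la\Xi,q\ra/|q|^2$ is analytic on all of $\Sigma$, and
$g=\la\Xi,r\ra/|r|^2$. Define
\begin{gather*}
\eta_0=p\times D_z\eta_{-1}+\varphi p=b_2\,\pb\times\pb'+\chi\pb,\\
\eta=b_0\zeta^{-2}p+\zeta^{-1}\eta_{-1}+\eta_0+b_2\zeta\pb .
\end{gather*}
The two expressions for $\eta_0$ give $p\times\eta_0=-D_z\eta_{-1}$ and
$\pb\times\eta_0=-b_2\pb'$. With \eqref{comm}, this shows that all nonzero powers
of $\zeta$ cancel in $\nabla^\zeta\eta$. What remains is
\[
F_1:=\nabla^\zeta_{\zb}\eta=D_{\zb}\eta_0+\pb\times\eta_{-1},\qquad
F_2:=\nabla^\zeta_z\eta=D_z\eta_0+b_2c .
\]
By flatness, $\nabla_z^\zeta F_1=\nabla_{\zb}^\zeta F_2$ for all $\zeta$. Hence
$F_1=f_1p$, $F_2=f_2\pb$ and $D_z(f_1p)=D_{\zb}(f_2\pb)$, where
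\begin{equation}\label{f12}
f_1=\la F_1,p\ra=\varphi_{\zb}+b_0e_z,\qquad f_2=\la F_2,\pb\ra=\chi_z .
\end{equation}
Taking inner products with $p$, $\pb$ and $c$, we get
\begin{equation}\label{system}
(f_1)_z=(ef_2)_{\zb},\qquad(ef_1)_z=(f_2)_{\zb},\qquad f_1j+f_2\bar j=0 .
\end{equation}

\emph{Step 2: $g$ extends analytically to $\Sigma$.} Near a zero of $r$, take an
analytic orthonormal frame of $q^\perp\subset E$. In this frame write
$r=\delta\,(r_1,r_2)$, with $r_1,r_2$ coprime in the factorial ring of convergent
power series. The component of $\Xi$ in $q^\perp$ is analytic and parallel to $r$,
so $\delta g$ is analytic. If $\delta$ is a unit we are done. Otherwise its lowest
order term divides a nonzero homogeneous harmonic polynomial, so it is a product
of pairwise independent real linear forms. Then $\delta$ is a product of defining
functions of distinct regular analytic arcs. It therefore suffices to prove that
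$g$ is bounded near a generic point of each such arc $\Gamma$.

Near such a point let $d$ be the signed Euclidean distance to $\Gamma$, and let
$s$ be the arc length of $\Gamma$, extended so that $(s,d)$ are normal
coordinates. We have $r=d\,\tilde r$, where $\tilde r$ is analytic and
$\varrho=|\tilde r|^2>0$. Consider the real one-form
$\beta=-4\la q\times\tilde r,D\tilde r\ra$, with components
$\beta_1=\beta(\partial_s)$ and $\beta_2=\beta(\partial_d)$. Since $p'=2iD_zr$,
\[
e=1+2d^2\varrho,\qquad j=d^2\beta(\partial_z).
\]
By \eqref{comm}, $j_{\zb}=\la p,p'\times\pb'\ra$, whose real part is
$-2\la r,D_xr\times D_yr\ra=O(d^3)$. That is,
\begin{equation}\label{div}
{\rm div}(d^2\beta)=O(d^3),
\end{equation}
and in particular $\beta_2=0$ on $\Gamma$. From the definition of $\Xi$ we also
compute
\begin{equation}\label{Xir}
2i\la\Xi,r\ra=b_0\big(e_{zz}+e\la p',p'\ra\big)-b_1j-b_2\bar j .
\end{equation}
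If $b_0=0$, this is $O(d^2)$ and $g$ is bounded. So assume $b_0=1$.

We claim that $\beta_1\not\equiv0$ on $\Gamma$. Along $\Gamma$, the derivatives of
$\Phi$ are parallel to $q$, and $D_sq$ is parallel to $\tilde r$. If $\beta_1$
vanished on $\Gamma$, the span of $\Phi,q,\tilde r$ would be a fixed hyperplane
$a^\perp$ along $\Gamma$. Then $\la a,\Phi\ra$ would solve $Lu=0$ with zero Cauchy
data, and $\Phi$ would not be full. This proves the claim.

The terms of order $d$ in \eqref{relation} give, on $\Gamma$,
\[
\pm i\beta_1d_z^2+2\varrho\,(b_1d_z+b_2d_{\zb})=0 .
\]
By the claim, $(b_1,b_2)\neq(0,0)$. Multiplying by $d_{\zb}^2$ and writing
$2d_z=\exp(i\vartheta)$, we find that $b_1\exp(-i\vartheta)+b_2\exp(-3i\vartheta)$
has zero real part. This allows only finitely many values of $\vartheta$ modulo
$2\pi$. Thus $\Gamma$ is a straight segment, and on it $\beta_1$ is a nonzero
constant multiple of $\varrho$.

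Now $\la Lr,\tilde r\ra=0$ gives $\partial_d\varrho=0$ on $\Gamma$, and the right
side of \eqref{Xir} equals $4d\,d_z\varrho_z+O(d^2)$. Hence
\[
g=\frac{g_0(s)}d+(\text{analytic function}),\qquad
g_0=C\,\frac{\partial_s\varrho}{\varrho}\Big|_\Gamma,
\]
for a constant $C\neq0$. By \eqref{f12}, the third equation in \eqref{system} says
that $\beta(\nabla g)$ is bounded, where the gradient is Euclidean. By \eqref{div},
$\beta_2=-\frac d3\,\partial_s\beta_1+O(d^2)$. So the coefficient of $1/d$ in
$\beta(\nabla g)$ gives
\[
\beta_1\,\partial_sg_0+\tfrac13g_0\,\partial_s\beta_1=0\quad\text{on }\Gamma,
\]
that is, $\partial_s^2(\varrho^{1/3})=0$. Therefore $|r_x|^2+|r_y|^2=\varrho$ is
the cube of an affine function of $s$ on $\Gamma$. By analyticity,
$|r_x|^2+|r_y|^2$ is given by the same formula on the whole line in $\C$ that
contains $\Gamma$. As this function is bounded, it is constant on the line. Hence
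$g_0=0$, and Step~2 is proved.

\emph{Step 3: $f_1=f_2=0$.} By Step~2, $\eta$, $f_1$ and $f_2$ are smooth on
$\Sigma$. In this step integrals and norms refer to $dx\,dy$. By \eqref{f12},
$f_1$ and $f_2$ have mean zero. By \eqref{system}, the Fourier coefficients of
$ef_2$ and $f_1$ at each nonzero frequency have equal modulus, and so do those of
$ef_1$ and $f_2$. By Parseval's identity, $\int e|f_1|^2$ and $\int e|f_2|^2$ are
both at most $\|f_1\|_2\|f_2\|_2$. Thus
\[
\int(e-1)\big(|f_1|^2+|f_2|^2\big)\leq0 .
\]
Since $e>1$ on $\Sigma'$, we get $f_1=f_2=0$. So $\nabla^\zeta\eta=0$, and
$\eta\neq0$ because the $b_k$ are not all zero.
\end{proof}

\subsection{The least length is even.}
The next lemma is false for general harmonic tori in $\esf^3$. The symmetry in its
proof is suggested by Daniel's sister correspondence~\cite{da}.

\begin{lemma}\label{lem:even}
A polynomial Killing field of least length has even length.
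\end{lemma}

\begin{proof}
The lowest coefficient of any polynomial Killing field satisfies
$p\times\eta_{k_0}=0$ and $D_{\zb}\eta_{k_0}=0$, so it is a constant multiple of
$p$. Likewise, the highest one is a constant multiple of $\pb$. It follows that
any two polynomial Killing fields satisfy $\eta\times\tilde\eta=0$. Otherwise
$\eta\times\tilde\eta$ would be a third one, and the lowest coefficient of
$\la\eta\times\tilde\eta,\eta\ra=0$ would be a nonzero multiple of $\la p,p\ra$.

Let $\eta$ have least length $\ell$. For no $\zeta_0\in\C^*$ is $\eta(\zeta_0)$
the zero section, as we could divide by $\zeta-\zeta_0$. The Laurent polynomial
$a(\zeta)=\la\eta(\zeta),\eta(\zeta)\ra$ has constant coefficients and $2\ell$
zeros in $\C^*$, counted with multiplicity. The field
$\eta^*(\zeta)=\overline{\eta(1/\bar\zeta)}$ is also a polynomial Killing field of
length $\ell$. So $\eta^*=f\eta$, where $f=\la\eta^*,\eta\ra/a$ is a rational
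function of $\zeta$ with no zeros or poles in $\C^*$. Hence the zeros of $a$ are
symmetric under $\zeta\mapsto1/\bar\zeta$. None lies on the unit circle, since
there $\eta(\zeta)$ is a multiple of a nonzero real section. Thus $a$ has exactly
$\ell$ zeros in $0<|\zeta|<1$. It suffices to show that $a(\zeta)a(-\zeta)$ is the
square of a rational function, for then each pair $\{\zeta,-\zeta\}$ carries an
even number of these zeros.

To this end we compare $\nabla^\zeta$ with $\nabla^{-\zeta}$ for $|\zeta|=1$. Let
$\nabla^0$ be the connection on $E=\iota(T\Sigma)\oplus\R\bn$ that is the
Levi-Civita connection of $\Sigma$ on the first summand and makes $\bn$ parallel.
By \eqref{diota},
$D_Y=\nabla^0_Y+\sqrt\varepsilon\,\nu\,\iota(Y)\times{}$. Consider the real unit
section
\[
v=v(\zeta)=\nu\bn+\iota\big(-i\zeta\,T^{1,0}+i\zeta^{-1}T^{0,1}\big),
\]
where $T^{1,0}=\frac2\lambda\bar A\,\partial_z$ and $T^{0,1}$ is its conjugate. We
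have
\[
w\times v=-i\nu w-\zeta^{-1}A\,\bn,\qquad
\bar w\times v=i\nu\bar w-\zeta\bar A\,\bn .
\]
So \eqref{danielz} says that $v$ is parallel for the real connection
$\widehat\nabla^\zeta$ defined by
\[
\widehat\nabla^\zeta_z=\nabla^0_z-(\zeta\bar m\,w+\zeta^{-1}\sigma\bar w)\times{} .
\]
By \eqref{Phiz}, $\nabla_z^\zeta-\widehat\nabla_z^\zeta$ is the cross product with
$(\zeta\bar m-\zeta^{-1}m)w+i\sqrt\varepsilon\,w\times v$. Put
$t=-i(\zeta\bar m-\zeta^{-1}m)\in\R$. For real $Y\in T\Sigma$ and $Z=\iota(JY)$, we
obtain
\[
\nabla^\zeta_Y=\widehat\nabla^\zeta_Y+(tZ-\sqrt\varepsilon\,v\times Z)\times{} .
\]
Let $R_0$ be the rotation of $E$ by the angle $\pi$ about $\bn$. It sends $Z$ to
$-Z$ and $v(-\zeta)$ to $v(\zeta)$, and it conjugates $\widehat\nabla^{-\zeta}$ to
$\widehat\nabla^\zeta$. Since $t$ is odd in $\zeta$,
\[
R_0\nabla^{-\zeta}_YR_0=\widehat\nabla^\zeta_Y+(tZ+\sqrt\varepsilon\,v\times Z)\times{} .
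\]
Let $R$ be the rotation about $v$ by the angle $2\arg(t+i\sqrt\varepsilon)$. This
angle is constant on $\Sigma$, so $R$ commutes with $\widehat\nabla^\zeta$. Also,
$R$ sends $tZ-\sqrt\varepsilon\,v\times Z$ to $tZ+\sqrt\varepsilon\,v\times Z$.
Hence $R\nabla^\zeta R^{-1}=R_0\nabla^{-\zeta}R_0$.

As $(t^2+\varepsilon)R^{-1}$ is a Laurent polynomial in $\zeta$, the field
\[
\tilde\eta(\zeta)=(t^2+\varepsilon)R^{-1}R_0\,\eta(-\zeta)
\]
is a polynomial Killing field. From $\eta\times\tilde\eta=0$ we conclude that
$\la\eta,\tilde\eta\ra^2=(t^2+\varepsilon)^2a(\zeta)a(-\zeta)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tori}]
By Lemma~\ref{lem:notfull}, it is enough to reach a contradiction when $\Phi$ is
full. By Lemmas~\ref{lem:pkf} and~\ref{lem:even}, there is a polynomial Killing
field of length zero or two. Length zero would give $p\times\pb=0$, that is,
$r\equiv0$, and then $\Phi$ would map into a great circle. So there is one of the
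form $\eta=c_1\zeta^{-1}p+\eta_0+c_2\zeta\pb$ with constants $c_1,c_2\neq0$.

The connections $\nabla^{\pm1}$ are the pullbacks of the left and right
parallelisms of $\esf^3$, so $\eta(\pm1)$ are restrictions of complexified Killing
fields of $\esf^3$. Taking the real or imaginary part of $\eta(1)-\eta(-1)$, we
find orthonormal linear coordinates $(u,u')$ on $\C$ and a skew matrix $B$ with
\[
\Phi_u=B\Phi .
\]
The matrix $G=\int_\Sigma\Phi\Phi^{\mathsf T}dx\,dy$ is positive definite.
Integrating $(\Phi\Phi^{\mathsf T})_u$ shows that $BG=GB$. Let $a_4=(0,0,0,1)$. By
\eqref{exact}, for every constant vector field $\partial$,
\begin{equation}\label{period}
\int_\Sigma\big(\la\Phi,a_4\ra\,\partial\Phi-\la\partial\Phi,a_4\ra\,\Phi\big)\,dx\,dy=0 .
\end{equation}
For $\partial=\partial_u$ this reads $2GBa_4=0$. So $Ba_4=0$, and since $B$ has
even rank there is a unit vector $a_3\perp a_4$ with $Ba_3=0$. The functions
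$\la\Phi,a_3\ra$, $\la\Phi,a_4\ra$ and $e$ depend only on $u'$, and the first two
solve $f''+4ef=0$. Their Wronskian is constant, and it vanishes by \eqref{period}
with $\partial=\partial_{u'}$. So they are linearly dependent, and $\Phi$ is not
full. This contradiction completes the proof.
\end{proof}

\section{Stability and isoperimetric domains.}\label{sec:iso}

\begin{proof}[Proof of Theorem~\ref{main}]
Constant mean curvature spheres lift to $X$, where they are rotational by the
theorem of Abresch and Rosenberg~\cite{ar}. Genus one is
Proposition~\ref{prop:tori}. Higher genus is excluded by
Proposition~\ref{prop:genus} when $\alpha\leq4/9$. When $4/9<\alpha<1$, it is
excluded in $X$ by the theorem of Torralbo and Urbano~\cite{tu} quoted in the
introduction.
\end{proof}

It remains to compare spheres with tori. A solid Hopf torus of volume $V$ in $X$
has boundary area $\sqrt{V(\cV-V)}$. We use the following description of the
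spheres, see~\cite{to,tu}. Up to congruence there is one sphere $S_H$ for each
$H\geq0$. It depends smoothly on $H$ and shrinks to a point as $H\to\infty$, and
$S_0$ is a great sphere that divides $X$ into congruent balls. Its area is
\begin{equation}\label{area}
\cA(u)=8\pi u^2\Big(1+\frac{1-y^2}{y}\artanh y\Big),\qquad
u=\frac1{\sqrt{1+4H^2}},\quad y=\sqrt\varepsilon\,u .
\end{equation}
For $H>0$, $S_H$ misses a fiber and lifts to an embedded bigraph in the universal
cover of the complement of that fiber. Let $V(u)$ be the volume of the ball that
this lift bounds. If $S_H$ is embedded, this ball is disjoint from its images by
deck transformations, so $V(u)$ is the volume of the mean convex side of $S_H$.
Thus $V(u)\to V(1):=\cV/2$ as $u\to1$. By the first variation formula,
$d\cA=2H\,dV$.

\begin{lemma}\label{lem:compare}
Let $u_*\in(0,1]$ be the first value with $V(u_*)=\cV/2$, and let
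$G=\cA^2-V(\cV-V)$.
\begin{enumerate}[(1)]
\item $\cA$ and $V$ increase strictly on $(0,u_*]$. If $u_*<1$, then $V>\cV/2$ on
$(u_*,1)$ and $\cA(1)>\cA(u_*)$.
\item If $\alpha>\alpha_1$, then $u_*=1$ and $G<0$ on $(0,1]$.
\item If $\alpha\leq\alpha_1$, then $G$ has a unique zero $u_0$ in $(0,u_*]$, with
$G<0$ on $(0,u_0)$ and $G>0$ on $(u_0,u_*]$. Moreover, $u_0=u_*$ if and only if
$\alpha=\alpha_1$, and in that case $u_*=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative of $\cA$ has the sign of $3y+(1-3y^2)\artanh y$. This function is
positive for $y^2\leq1/3$. It changes sign exactly once in $(0,1)$, since
$3y/(3y^2-1)$ decreases for $y^2>1/3$, and it is still positive at $y^2=7/8$. So
$\cA$ and $V$ increase and then possibly decrease, and $u_*=1$ if
$\alpha\geq1/8$. Item~(1) follows, because
$\cA(1)-\cA(u_*)=-2\int_{u_*}^1(V-\cV/2)\,dH$.

We have $dG=\gamma\,dV$ with $\gamma=4H\cA+2V-\cV$, and
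$d\gamma=\frac1{Hu}\,d(\cA/u)$. By \eqref{area}, the derivative of $\cA/u$ has the
sign of $1-y\artanh y$. So $\gamma$ increases and then possibly decreases, with
$\gamma(0)=-\cV$ and $\gamma(1)=0$. Consequently, on $(0,u_*]$ the function $G$
decreases strictly from $0$ and then possibly increases strictly. It remains to
find the sign of $G(u_*)$, which is that of $\cA(u_*)-\cV/2$.

Suppose $\alpha\geq1/8$, and write $\sqrt\alpha=1/\cosh t$. Then
\[
\frac{\cA(u_*)}{\cV/2}=\frac{\cA(1)}{8\pi^2\sqrt\alpha}
=\frac1\pi\Big(\cosh t+\frac t{\sinh t}\Big).
\]
This increases strictly with $t$, since $t\cosh t-\sinh t<\sinh^3t$, and it equals
$1$ at $\alpha=\alpha_1>1/8$.

Suppose now that $\alpha=\frac18-\delta$ with $\delta>0$, and, for a
contradiction, that $\cA(u_*)\leq V(u_*)$. We use the expansion
\[
\frac{1-y^2}y\artanh y=1-\sum_{k\geq1}\frac{2y^{2k}}{4k^2-1}
\geq1-\frac23y^2-\frac13y^4 .
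\]
It shows that $\cA/u^2$ decreases, so $u^2\leq u_*^2\,\cA(u)/\cA(u_*)$ for
$u\leq u_*$. Hence
\[
1\leq\frac{V(u_*)}{\cA(u_*)}
=\frac1{\cA(u_*)}\int_0^{u_*}\frac{u\,d\cA}{\sqrt{1-u^2}}
\leq\int_0^1\frac{u_*\sqrt s\,ds}{\sqrt{1-u_*^2s}} .
\]
The last integral increases with $u_*$, and for $u_*^2=6/7$ it equals
$\frac76\big(\arctan\sqrt6-\frac{\sqrt6}7\big)<0.98$. So $u_*^2>6/7$. At $u^2=6/7$
we have $y^2=\frac34+\frac67\delta$, and the expansion gives
\[
\frac{\cA(u_*)}{8\pi}>\frac67\Big(2-\frac23y^2-\frac13y^4\Big)\geq\frac98-\delta
>\frac\pi{\sqrt8}-4\delta\geq\pi\sqrt\alpha=\frac{\cV/2}{8\pi} .
\]
This contradiction shows that $G(u_*)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{iso}]
We use some standard facts, see~\cite{ros}. Isoperimetric domains exist for every
volume, and their boundaries are smooth and embedded. Since $\Ric>0$, these
boundaries are connected and weakly stable. The least area $I(V)$ is a continuous
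concave function, symmetric about $\cV/2$, and twice the inward mean curvature lies
between its one-sided derivatives. So $H\geq0$ if $V<\cV/2$. For $V=\cV/2$ this
holds after passing to the complement if necessary.

By Theorem~\ref{main} and item~(1) of Lemma~\ref{lem:compare}, an isoperimetric
domain of volume $V(u)$, $u\in(0,u_*]$, is either a solid Hopf torus or a ball
bounded by the sphere with parameter $u$. Hence $I^2-V(\cV-V)$ is nonpositive, and
at each such $u$ it equals $0$ or $G(u)$. Where $G>0$, the solid torus is
therefore the only solution.

On the interval where $G<0$, continuity shows that $I^2-V(\cV-V)$ is identically
$0$ or identically $G$. The second alternative holds, because small spheres are
embedded. So on this interval the sphere is embedded, and it bounds the only
solution.

Finally, at $V_0=V(u_0)$ the solid torus is a solution by continuity of $I$. The
limit of the balls as $u\nearrow u_0$ is also a solution, by lower semicontinuity
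of perimeter. Its boundary lies in the image of a rotational sphere, so it is not
a solid Hopf torus, and hence it is the ball with parameter $u_0$.
\end{proof}

\begin{remark}
In the lens spaces of Theorem~\ref{main} with $\alpha\leq4/9$, it follows in the
same way that isoperimetric domains are bounded by rotational spheres or Hopf
tori. For $4/9<\alpha<1$, Proposition~\ref{prop:tori} still applies to these
quotients, but our argument does not exclude genus two or three there.
\end{remark}

\begin{remark}
The map $\Phi$ takes values in a sphere only if $\alpha\leq1$, and it uses the
fourth Killing field. So we obtain nothing about Berger spheres with $\alpha>1$,
or about metrics with a three-dimensional isometry group. In view of
Theorem~\ref{main}, it is natural to ask: \emph{is every weakly stable surface in
a homogeneous three-sphere either a sphere, or a torus invariant under a
one-parameter group of isometries?}
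\end{remark}

\end{document}
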